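\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcounter{claims}[theorem]
\newtheorem{claim}[claims]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title{Measure equivalence and W$^*$-equivalence of finitely presented
groups are $\Sigma^1_1$-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the exact complexity of three classification problems for finitely
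presented groups: measure equivalence, orbit equivalence, and isomorphism of
group von Neumann algebras. Each is a $\Sigma^1_1$-complete equivalence
relation under computable reducibility, and the hardness holds for groups with
uniformly solvable word problem. In particular none of them is
hyperarithmetic. By comparison, isomorphism is $\Sigma^0_1$-complete for
finitely presented groups (C.\ Miller) and $\Sigma^0_3$-complete for finitely
generated recursively presented groups (Andrews, Harrison-Trainor, and Ho).
\end{abstract}

\section{Introduction}

After the Adyan--Rabin theorem, almost any attempt to classify finitely
presented groups is known to lead to an undecidable problem. What remains is
to say how hard each such problem is. Since a classification problem is an
equivalence relation, the appropriate comparison is the following one. For
equivalence relations $E$ and $F$ on $\omega$, a \emph{computable reduction}
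of $E$ to $F$ is a computable function $\Phi$ with
$n\mathrel{E}m\Leftrightarrow\Phi(n)\mathrel{F}\Phi(m)$. An equivalence
relation is \emph{complete} for a complexity class if it lies in the class and
all equivalence relations in the class computably reduce to it. This is
stronger than completeness as a set of pairs.

For isomorphism the answer is known. C.\ Miller \cite{Mi} proved that it is
$\Sigma^0_1$-complete on finite presentations. Andrews, Harrison-Trainor, and
Ho \cite{AHH} proved that it is $\Sigma^0_3$-complete on finitely generated
recursive presentations. In both cases the problem is exactly as complicated
as its definition. We prove the corresponding result for the classifications
of groups that are studied in ergodic theory and operator algebras.

\subsection{The Classification Problems}

Let $G$ and $H$ be countable groups. A \emph{measure coupling} of $G$ and $H$
is a non-zero standard $\sigma$-finite measure space with commuting
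measure-preserving actions of $G$ and $H$, each of which has a fundamental
domain of finite measure. The groups are
\begin{itemize}
\item \emph{measure equivalent} if they have a measure coupling
(Gromov \cite{Gr});
\item \emph{orbit equivalent} if they have free actions with the same orbits
on a standard probability space, preserving the measure; equivalently, if they
have a measure coupling with a common fundamental domain (see \cite{Fu});
\item \emph{W$^*$-equivalent} if there is a trace-preserving isomorphism
$L(G)\cong L(H)$ of their group von Neumann algebras.
\end{itemize}
For icc groups (those whose non-trivial conjugacy classes are infinite), every
isomorphism $L(G)\cong L(H)$ preserves the trace.

Each definition asserts that a certain infinite object exists, and is
$\Sigma^1_1$. One might expect that for groups given by a finite amount of
data the quantifier over infinite objects can be removed. It cannot.

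\begin{theorem}\label{thm:main}
On finite presentations of groups, each of measure equivalence, orbit
equivalence, and W$^*$-equivalence is a $\Sigma^1_1$-complete equivalence
relation.
\end{theorem}

One reduction works for all three. Ishan, Peterson, and Ruth \cite{IPR}
introduced \emph{von Neumann equivalence}, which is implied by each of the
three relations; we recall it in Section~\ref{sec:rigid}.

\begin{theorem}\label{thm:strong}
Let $E$ be a $\Sigma^1_1$ equivalence relation on $\omega$. There is a
computable sequence of finite presentations of icc groups $G_n$, with
uniformly solvable word problem, such that:
\begin{enumerate}
\item if $n\mathrel{E}m$, then $G_n$ and $G_m$ are orbit equivalent and
$L(G_n)\cong L(G_m)$;
\item otherwise, $G_n$ and $G_m$ are not von Neumann equivalent.
\end{enumerate}
\end{theorem}

Thus classifying finitely presented groups in any of these senses is as hard
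as classifying all computable graphs up to isomorphism, which is
$\Sigma^1_1$-complete by \cite{FFHKMM}. There is no complete system of
invariants consisting of countably many real numbers which depend
hyperarithmetically on the presentation. Even the class of one group can be
$\Sigma^1_1$-complete as a set (Corollary~\ref{cor:one}).

\subsection{Earlier Work and the Method}

The three problems are undecidable by the Adyan--Rabin theorem, since the
class of the trivial group consists of the finite groups, or of the trivial
group alone. We know of no stronger published lower bound for finite
presentations. Analytic completeness is known for related problems whose
instances are coded by reals, such as isomorphism of separable II$_1$ factors
\cite{ST}. Higman's embedding theorem does not transfer such results to finite
presentations, because it gives no control over the equivalence class of the
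larger group.

We pass through graphs on which a fixed finitely presented group acts. In
Section~\ref{sec:groups} we turn such a graph into a group, starting from the
graph-wreath product of Kropholler and Martino \cite{KM}. An invariant random
isomorphism of graphs then gives both an orbit equivalence and a
W$^*$-equivalence. In Section~\ref{sec:rigid} we show that a von Neumann
equivalence gives back a quantum homomorphism of graphs, in the sense of
\cite{MR}. The strategy there, locating vertex groups by property (T), is that
of Adams--Spatzier \cite{AS} and Kida \cite{Ki} in ergodic theory, and of
Ioana--Peterson--Popa \cite{IPP} and Chifan--Ioana \cite{CI} in operator
algebras. In Section~\ref{sec:graphs} we build the graphs. They code a system
of linear equations over $\F$, an idea which goes back to Cai, F\"urer, and
Immerman \cite{CFI}. Our system lives on $\Z^2$ and has infinitely many
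unknowns at each site. A solution spreads an infinite path through a tree over
sparser and sparser subsets of the plane. (Paths through trees were coded into
tilings in a different way by Harel \cite{Har}.) Section~\ref{sec:end} puts
the pieces together.

\section{Coding graphs into groups}\label{sec:groups}

Fix a finitely presented group $\Gamma_0$ and let
$\Gamma=\Gamma_0\times\Z^2$. Let $X=(\mathbb{R}/\Z)^3$ with Haar measure
$\mu$. We let $\Gamma_0$ act trivially on $X$, and $(q_1,q_2)\in\Z^2$ act by
\[(x_1,x_2,x_3)\mapsto(x_1+q_1x_3,\ x_2+q_2x_3,\ x_3).\]
The action of $\Z^2$ is free on an invariant conull set. The action on $X$ is
dual to an action of $\Gamma$ on $Y=\Z^3$, so $L(Y)=L^\infty(X)$
equivariantly.

For $i\geq1$, fix a torsion-free cocompact lattice $W_i$ in $\Sp(i+1,1)$
\cite{Bo}. It is a hyperbolic group with property (T) \cite{BHV}. Its maximal
cyclic subgroups are malnormal, as in any torsion-free hyperbolic group.

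\begin{defn}
A \emph{$\Gamma$-graph} $\mc G$ is a graph with an action of $\Gamma$ which
has finitely many orbits of vertices and of edges, has finitely generated
vertex stabilizers, and has no edge within an orbit of vertices. We fix
representatives $v_1,\dots,v_k$ of the orbits of vertices, and say that the
vertices $gv_i$ have \emph{color} $i$.
\end{defn}

Let $A(\mc G)$ be the right-angled Artin group with a generator $a_v$ for each
vertex $v$, where $a_u$ and $a_v$ commute when $u$ and $v$ are adjacent. Write
$a_i=a_{v_i}$, and put
\[K(\mc G)=\big((A(\mc G)\times Y)\rtimes\Gamma\big)\times W_{k+1}.\]
The group $G(\mc G)$ is obtained by amalgamating $K(\mc G)$ with each of
$W_1,\dots,W_k$, identifying $a_i$ with a fixed generator of a maximal cyclic
subgroup of $W_i$.

Let $\mc T$ be the Bass--Serre tree of this amalgam. Every edge of $\mc T$
joins a \emph{$K$-vertex} $gK(\mc G)$ to a \emph{$W_i$-vertex} $gW_i$, and has
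infinite cyclic stabilizer. By malnormality, two distinct edges at a
$W_i$-vertex have no non-trivial common stabilizer.

\begin{lemma}\label{lem:fp}
The group $G(\mc G)$ is icc and finitely presented. A presentation can be
computed from generators of the stabilizers of the $v_i$ and representatives
of the orbits of edges. Its word problem can be solved uniformly from
algorithms for the word problem of $\Gamma$ and for equality and adjacency of
vertices.
\end{lemma}

\begin{proof}
To present $A(\mc G)\rtimes\Gamma$, add to $\Gamma$ the generators $a_i$, the
relations saying that $a_i$ commutes with generators of the stabilizer of
$v_i$, and a relation $[a_i,ga_jg^{-1}]=1$ for each representative edge
$\{v_i,gv_j\}$. The rest of the construction adds finitely many generators and
relations.

A word in $A(\mc G)$ lies in the right-angled Artin group of a finite induced
subgraph, which is a retract. This solves the word problem in $K(\mc G)$.
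Membership in $\la a_i\ra$ is decidable in $K(\mc G)$, because the exponent
sum in $a_i$ tells us which power to test. It is decidable in $W_i$, because
cyclic subgroups of $W_i$ are undistorted. The normal form theorem for
amalgams \cite[IV.2]{LS} now solves the word problem in $G(\mc G)$.

Suppose $g$ has finite conjugacy class. For each $W_i$-vertex $y$, it
centralizes a finite-index subgroup of the stabilizer of $y$. That subgroup
fixes no other vertex, so $gy=y$. Hence $g$ fixes $\mc T$, and $g=1$.
\end{proof}

From now on, $\mc G$ and $\mc G'$ are $\Gamma$-graphs on the same $\Gamma$-set
of vertices, with the same $v_i$. We write $G,K,\mc T$ and $G',K',\mc T'$ for
the associated objects.

\begin{defn}
An \emph{$X$-isomorphism} from $\mc G$ to $\mc G'$ is a tuple of measurable
maps $c_i\colon X\to\Gamma_0$ such that, for almost every $x$, the formula
\[\sigma^x(gv_i)=g\,c_i(g^{-1}x)\,v_i\]
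gives a well-defined graph isomorphism $\mc G\to\mc G'$.
\end{defn}

\begin{theorem}\label{thm:positive}
If there is an $X$-isomorphism from $\mc G$ to $\mc G'$, then $G$ and $G'$ are
orbit equivalent and W$^*$-equivalent.
\end{theorem}

\begin{proof}
Discard an invariant null subset of $X$. Put $\tau_i^x(g)=gc_i(g^{-1}x)$. As
$\Gamma_0$ acts trivially on $X$, this is a permutation of $\Gamma$, with
inverse $g\mapsto gc_i(g^{-1}x)^{-1}$.

Killing $A(\mc G)$, $Y$ and all the $W_i$ gives a retraction $G\to\Gamma$, so
$G=N\rtimes\Gamma$. The kernel $N$ is obtained by amalgamating
$A(\mc G)\times Y\times W_{k+1}$ with one copy $gW_ig^{-1}$ of $W_i$ for each
$g\in\Gamma$ and $i\leq k$, along $\la a_{gv_i}\ra$. Likewise
$G'=N'\rtimes\Gamma$. So there is an isomorphism $\psi_x\colon N\to N'$ which
is the identity on $Y\times W_{k+1}$ and satisfies
\[\psi_x(a_v)=a_{\sigma^x(v)},\qquad
\psi_x(gzg^{-1})=\tau_i^x(g)\,z\,\tau_i^x(g)^{-1}\quad(z\in W_i).\]
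Since $\tau_i^{\gamma x}(\gamma g)=\gamma\tau_i^x(g)$, we have
\begin{equation}\label{eq:equiv}
\psi_{\gamma x}(\gamma\nu\gamma^{-1})=\gamma\,\psi_x(\nu)\,\gamma^{-1}
\qquad(\gamma\in\Gamma,\ \nu\in N).
\end{equation}

By \eqref{eq:equiv}, the formulas $\nu(g',x)=(\psi_x(\nu)g',x)$ and
$\gamma(g',x)=(\gamma g',\gamma x)$ define a measure-preserving action of $G$
on $G'\times X$. It commutes with the action of $G'$ by right multiplication
on the first coordinate, and $\{1\}\times X$ is a fundamental domain for both
actions. So $G$ and $G'$ are orbit equivalent.

Next, $L(A(\mc G)\times Y)$ is the algebra of bounded measurable functions
$X\to L(A(\mc G))$. Applying $\psi_x$ at the point $x$ gives a
trace-preserving isomorphism onto $L(A(\mc G')\times Y)$, which is
$\Gamma$-equivariant by \eqref{eq:equiv}. It extends to a trace-preserving
isomorphism $\Psi\colon L(K)\to L(K')$ fixing $\Gamma\times W_{k+1}$. Both
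$\Gamma_0$ and $a_i$ commute with $L^\infty(X)$. Therefore
\[u_i=\sum_{c\in\Gamma_0}1_{\{x\,:\,c_i(x)=c\}}\,c\]
is a unitary in $L(K')$, and $\Psi(a_i)=u_ia_iu_i^*$.

We extend $\Psi$ over $W_1,\dots,W_k$ in turn. At step $i$, the isomorphism
$\mathrm{Ad}(u_i^*)\circ\Psi$ is the identity on $L(\la a_i\ra)$. So it
extends, by the identity on $L(W_i)$, to the tracial amalgamated free products
with $L(W_i)$ over $L(\la a_i\ra)$. Composing with $\mathrm{Ad}(u_i)$ gives an
extension of $\Psi$. After $k$ steps we have $L(G)\cong L(G')$.
\end{proof}

\section{Recovering the graph from a coupling}\label{sec:rigid}

Let $\mc M\neq0$ be a von Neumann algebra with a faithful normal semifinite
trace $\Tr$. A \emph{fundamental domain} for an action of a group on $\mc M$
is a projection whose translates are orthogonal and sum to $1$. Two groups are
\emph{von Neumann equivalent} \cite{IPR} if they have commuting
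trace-preserving actions on such an algebra, each with a fundamental domain of
finite trace. A measure coupling $\Omega$ gives the example $L^\infty(\Omega)$.
If $L(G)=L(G')=M$, we may take $\mc M=B(L^2M)$, where the groups conjugate by
left and by right multiplications; the projection onto $\mathbb{C}1$ is a
fundamental domain for both.

\begin{defn}
A \emph{measurement} with values in a countable set $Z$ is a family of
projections, indexed by $Z$, with sum $1$. A \emph{quantum homomorphism}
$\mc G\to\mc G'$ assigns to each vertex $u$ of $\mc G$ a measurement
$(P_{u,u'})_{u'}$ with values in the vertices of $\mc G'$ of the same color.
All of these act on one non-zero Hilbert space, and we require
$P_{u,u'}P_{v,v'}=0$ whenever $u,v$ are adjacent and $u',v'$ are not.
\end{defn}

\begin{theorem}\label{thm:rigid}
If $G$ and $G'$ are von Neumann equivalent, then there is a quantum
homomorphism $\mc G\to\mc G'$.
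\end{theorem}

We tell the vertex groups apart by their Cowling--Haagerup constants. For a
countable group $S$, the constant $\Lambda(S)$ is the infimum of the numbers
$C$ for which there is a net of finitely supported functions $\varphi\to1$
pointwise on $S$, each of the form
\begin{equation}\label{eq:HS}
\varphi(s^{-1}s')=\la\eta(s'),\zeta(s)\ra,\qquad
\sup\|\eta\|\cdot\sup\|\zeta\|\leq C,
\end{equation}
for maps $\eta,\zeta$ from $S$ to a Hilbert space. The value is the same if we
allow $\varphi$ to be any matrix coefficient of a multiple of the regular
representation. The constant is $1$ for amenable groups and does not increase
on passing to subgroups \cite[\S12.3]{BO}. By \cite{CH},
$\Lambda(W_i)=2i+1$. In particular $\Lambda(K),\Lambda(K')\geq2k+3$.

Fix $(\mc M,\Tr)$ witnessing that $G$ and $G'$ are von Neumann equivalent, and
a fundamental domain $f_0$ for $G'$ with finite trace. A subgroup $S\leq G'$
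has the fundamental domain $f=\sum_r r(f_0)$, where $r$ runs over
representatives of the cosets $Sr$. For positive $S$-invariant $\alpha$, put
$\Tr_S(\alpha)=\Tr(f\alpha f)$. If $w$ is $S$-invariant and $f'$ is any
fundamental domain for $S$, then
\[\|wf\|_2^2=\sum_{s}\|s(f')wf\|_2^2=\sum_s\|f'ws^{-1}(f)\|_2^2
=\|w^*f'\|_2^2.\]
So $\Tr_S$ is a trace on the $S$-invariant elements which does not depend on
the fundamental domain, and hence is $G$-invariant. It is faithful and normal.

\begin{defn}
Let $L\leq G$ and let $Z$ be a countable $G'$-set. An \emph{$L$-field over
$Z$} is a family $(\alpha_z)_{z\in Z}$ of positive $L$-invariant elements of
$\mc M$ such that $\sum_z\alpha_z\leq1$ and $h(\alpha_z)=\alpha_{hz}$ for
$h\in G'$.
\end{defn}

For a measure coupling, the basic example is the family of fibers of an
$L$-invariant, $G'$-equivariant map $\Omega\to Z$. The transfer of multipliers
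in the next lemma adapts the argument that weak amenability is invariant under
von Neumann equivalence \cite{Is}.

\begin{lemma}\label{lem:field}
Let $(\alpha_z)$ and $(\beta_{z'})$ be $L$-fields. Suppose that
$\alpha_z\neq0$ and $S$ is the stabilizer of $z$, or that
$\alpha_z\beta_{z'}\neq0$ and $S$ is the stabilizer of $(z,z')$. Then
$\Lambda(L)\leq\Lambda(S)$, and if $S$ is trivial then $L$ is finite. In the
first case, also $\Tr_S(\alpha_z)<\infty$.
\end{lemma}

\begin{proof}
The second case follows from the first, applied to the field
$(\alpha_z^{1/2}\beta_{z'}\alpha_z^{1/2})$. In the first case,
\[\Tr_S(\alpha_z)=\sum_r\Tr(f_0\,\alpha_{r^{-1}z})\leq\Tr(f_0).\]
So some spectral projection $p\neq0$ of $\alpha_z$ is $(L\times S)$-invariant
and has $\Tr_S(p)<\infty$. Since $L$ has a fundamental domain, $L^2(\mc M)$ is
a multiple of its regular representation. If $S$ is trivial, then $p$ is an
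invariant vector in $L^2(\mc M)$, so $L$ is finite.

Let $f$ be a fundamental domain for $S$ and put $\xi=pfp$. Then
$0<\Tr(\xi)=\|pf\|_2^2<\infty$. Given a finitely supported $\varphi$ on $S$
satisfying \eqref{eq:HS}, define
\[\hat\varphi(l)=\Tr(\xi)^{-1}\sum_{s\in S}\varphi(s)\Tr\big(\xi\cdot ls(\xi)\big)
\qquad(l\in L).\]
This is a matrix coefficient of $L^2(\mc M)$. Since $\sum_sls(\xi)=p$, the
number $\hat\varphi(l)$ is the integral of $\varphi$ against a probability
measure on $S$ which depends only on $l$. So $\hat\varphi\to1$ pointwise when
$\varphi\to1$ boundedly and pointwise. Put
\[\hat\zeta(l)=\sum_s ls(f)\,pf\otimes\zeta(s),\qquad
\hat\eta(l)=(p\otimes1)\sum_s ls(f)\,pf\otimes\eta(s).\]
The terms in each sum are orthogonal, so
$\sup\|\hat\eta\|\cdot\sup\|\hat\zeta\|\leq C\Tr(\xi)$. Also,
\begin{align*}
\la\hat\eta(l'),\hat\zeta(l)\ra
&=\sum_{r,s\in S}\varphi(r)\Tr\big(fp\cdot ls(f)\cdot p\cdot l'sr(f)\cdot pf\big)\\
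&=\sum_{r,s\in S}\varphi(r)\Tr\big(s^{-1}(f)\cdot l(\xi)\cdot l'r(\xi)\big)
=\Tr(\xi)\,\hat\varphi(l^{-1}l').
\end{align*}
Thus $\hat\varphi$ satisfies \eqref{eq:HS} with the same $C$.
\end{proof}

The next lemma is a version, for couplings, of the fixed point theorems in
\cite{AS,IPP}. Its proof uses Popa's malleability argument \cite{Po}.

\begin{lemma}\label{lem:T}
Let $T\leq G$ have property (T) and $\Lambda(T)>1$. Let $q\neq0$ be a
$(T\times G')$-invariant projection in $\mc M$. Then there is a non-zero
$T$-field over the vertices of $\mc T'$ whose members lie in $q\mc Mq$.
\end{lemma}

\begin{proof}
Let $\mc D$ be the abelian von Neumann algebra generated by independent
uniform signs $\varepsilon_e$, one for each edge of $\mc T'$. The group $G'$
permutes the signs and $G$ fixes them, so $G\times G'$ acts on
$\mc M\mathbin{\bar\otimes}\mc D$. Let $\iota$ be the automorphism reversing
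all the signs. Each $w\in\mc M\mathbin{\bar\otimes}\mc D$ has a Fourier
expansion $\sum_Fw_F\otimes\prod_{e\in F}\varepsilon_e$ over the finite sets
$F$ of edges, and $\sum_Fw_F^*w_F\leq\|w\|^2$.

Orient each edge away from its $K$-vertex, and fix a vertex $o$. For
$h\in G'$ and $\theta\in\mathbb{R}$, put
\[\omega_\theta(h)=\prod_{e\in[o,ho]}\exp(\pm i\theta\varepsilon_e),\]
where the sign records whether the path from $o$ to $ho$ agrees with the
orientation of $e$. These central unitaries satisfy
$\omega_\theta(hh')=\omega_\theta(h)\,h(\omega_\theta(h'))$. Let
\[\mc N_\theta=\{w\in\mc M\mathbin{\bar\otimes}\mc D:
h(w)=\omega_\theta(h)^*w\text{ for all }h\in G'\}.\]
These spaces are $G$-invariant, with
$\mc N_\theta\mc N_{\theta'}\subseteq\mc N_{\theta+\theta'}$ and
$\mc N_\theta^*=\iota(\mc N_\theta)=\mc N_{-\theta}$. The fundamental domain
$f_0\otimes1$ gives, as above, a finite $G$-invariant trace $\tr$ on
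$\mc N_0$. We give $\mc N_\theta$ the norm $\tr(w^*w)^{1/2}$.

\begin{claim}
For all small $\theta$ there is a non-zero $T$-invariant $w\in\mc N_\theta q$.
\end{claim}
\begin{proof}
The unitary $U=\sum_hh(f_0)\otimes\omega_\theta(h)$ lies in $\mc N_\theta$.
For each $t\in T$, dominated convergence gives
\[\tr(U^*t(U))=\sum_h\Tr\big(f_0\cdot th(f_0)\big)(\cos\theta)^{d(o,ho)}
\longrightarrow\Tr(f_0)=\tr(1)\qquad(\theta\to0).\]
So $t(Uq)-Uq$ tends to $0$ in norm, while $Uq$ has constant non-zero norm. By
property (T), for small $\theta$ the projection of $Uq$ to the $T$-invariant
vectors in the completion of $\mc N_\theta$ is non-zero. This projection lies
in the closed convex hull of the orbit of $Uq$. It belongs to
$\mc N_\theta q$, since the contractions in $\mc N_\theta=U\mc N_0$ form a
complete set.
\end{proof}

\begin{claim}
If $\mc N_\theta q$ has a non-zero $T$-invariant element, so does
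$\mc N_{2\theta}q$.
\end{claim}
\begin{proof}
First let $z\in\mc N_0$ be a $T$-invariant contraction. Then $(z_F^*z_F)$ is a
$T$-field. A non-empty $F$ has virtually cyclic stabilizer, so $z_F=0$ by
Lemma~\ref{lem:field}. Hence $\iota(z)=z$.

Now let $w\in\mc N_\theta q$ be non-zero and $T$-invariant. Then
$w'=\iota(w)^*w$ is a $T$-invariant element of $\mc N_{2\theta}q$, and
$w'^*w'=w^*\iota(ww^*)w=(w^*w)^2\neq0$.
\end{proof}

Starting from $\theta=\pi/2^j$ with $j$ large, we obtain a non-zero
$T$-invariant contraction $w\in\mc N_{\pi/2}q$. As
$\exp(\pm i\pi\varepsilon_e/2)=\pm i\varepsilon_e$, the element $h(w_F)$ equals
$w_{hF\triangle[o,ho]}$ up to a scalar of modulus one. Let $O(F)$ be the
symmetric difference of $\{o\}$ and the set of vertices which meet an odd
number of edges of $F$. It has odd cardinality, and
$O(hF\triangle[o,ho])=hO(F)$. The circumcenter of $O(F)$ is a vertex or the
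midpoint of an edge. Let $c(F)$ be that vertex, or the $K$-vertex of that
edge. Then $\alpha_{x'}=\sum_{c(F)=x'}w_F^*w_F$ is the required field.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
\setcounter{claims}{0}
We write $x,y$ for vertices of $\mc T$ and $x',y'$ for vertices of $\mc T'$.
Their stabilizers are $G_x$ and $G'_{x'}$.

\begin{claim}
There are projections $p_{x,x'}\in\mc M$ with $\sum_{x'}p_{x,x'}=1$ and
$gh(p_{x,x'})=p_{gx,hx'}$ for $g\in G$ and $h\in G'$.
\end{claim}
\begin{proof}
Let $T_x=G_x$ if $x$ is a $W_i$-vertex, and $T_x=gW_{k+1}g^{-1}$ if $x=gK$.
Let $p_{x,x'}$ be the join of the supports of $\alpha_{x'}$, as $\alpha$
ranges over all $T_x$-fields over the vertices of $\mc T'$. This definition is
equivariant. A pair of distinct vertices has cyclic stabilizer. So by
Lemma~\ref{lem:field}, the $p_{x,x'}$ are orthogonal for fixed $x$. The
projection $1-\sum_{x'}p_{x,x'}$ is $(T_x\times G')$-invariant, and is zero by
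Lemma~\ref{lem:T}.
\end{proof}

In particular $(p_{x,x'})_{x'}$ is a $G_x$-field.

\begin{claim}
If $p_{x,x'}\neq0$, then $x$ and $x'$ are both $K$-vertices, or both
$W_i$-vertices for the same $i$.
\end{claim}
\begin{proof}
Exchanging the roles of $G$ and $G'$ gives equivariant projections
$q_{x,x'}$ with $\sum_xq_{x,x'}=1$. Let $p=p_{x,x'}$ and $S=G'_{x'}$. The
numbers $\Tr_S(p\,q_{y,x'}\,p)$ are constant as $y$ ranges over a $G_x$-orbit,
and their sum is $\Tr_S(p)<\infty$. Every $y\neq x$ has infinite $G_x$-orbit,
so $p\,q_{y,x'}\,p=0$ for such $y$. Hence $q_{x,x'}\neq0$. Applying
Lemma~\ref{lem:field} in both directions gives
$\Lambda(G_x)=\Lambda(G'_{x'})$, and the claim follows.
\end{proof}

Let $x_0$ and $x_0'$ be the vertices $K$ and $K'$. The $K$-vertices of
$\mc T'$ form one orbit, so $P=p_{x_0,x_0'}$ is non-zero. Our quantum
homomorphism will lie in $P\mc MP$.

Let $u$ be a vertex of $\mc G$ of color $i$. Choose $g\in\Gamma$ with
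$u=gv_i$, and let $y=gW_i$. Then $a_u$ fixes both $x_0$ and $y$. For an edge
$e$ of $\mc T'$ with $K$-vertex $x'$ and other vertex $y'$, put
\[r^u_e=p_{x_0,x'}\,p_{y,y'}.\]
This is zero unless $y'$ is a $W_i$-vertex.

\begin{claim}
The $r^u_e$ are projections. They form an $\la a_u\ra$-field, and
$\sum_{e\ni x_0'}r^u_e=P$.
\end{claim}
\begin{proof}
Let $x'$ be a $K$-vertex and $y'$ a $W_i$-vertex which are not adjacent. The
path between them has some $W_j$-vertex in its interior, so $(x',y')$ has
trivial stabilizer. By Lemma~\ref{lem:field} for $L=\la a_u\ra$, we get
$p_{x_0,x'}p_{y,y'}=0$.

For distinct $K$-vertices $x',x''$ we have
$\sum_{y'}p_{x_0,x'}\,p_{y,y'}\,p_{x_0,x''}=0$. Only a common neighbor of $x'$
and $x''$ can contribute, and there is at most one, so every term is zero.
Therefore $p_{y,y'}$ commutes with each $p_{x_0,x'}$, and the claim follows.
\end{proof}

An edge $e$ of $\mc T'$ is a coset $h\la a_j\ra$, and $t(e)=ha_jh^{-1}$
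generates its stabilizer. If $e$ contains $x_0'$, then $t(e)$ is conjugate in
$A(\mc G')$ to $a_{u'}$ for a vertex $u'$ of color $j$. Abelianizing
$A(\mc G')$ shows that $u'$ is unique. For a $K$-vertex $x'$ and $t\in G'$,
put
\[R^u_{x',t}=\sum\{r^u_e: e\ni x',\ t(e)=t\}.\]

\begin{claim}
If $v$ is adjacent to $u$, then $(R^u_{x',t})$ is an $\la a_v\ra$-field.
\end{claim}
\begin{proof}
By equivariance it is enough to show that $a_v$ fixes $R^u_{x_0',t}$. Suppose
two edges $e,e'$ at $x_0'$ have a non-trivial common stabilizer, so
$t(e)^j=t(e')^{j'}$ with $j,j'\neq0$. Abelianizing gives $j=j'$. Right-angled
Artin groups are bi-orderable \cite{DT} and so have unique roots. Thus
$t(e)=t(e')$.

Since $a_v$ commutes with $a_u$, the family $(a_v(r^u_e))$ is also an
$\la a_u\ra$-field. So Lemma~\ref{lem:field} gives
$R^u_{x_0',t}\cdot a_v(R^u_{x_0',t'})=0$ for $t\neq t'$. Both of the families
$(R^u_{x_0',t})_t$ and $(a_v(R^u_{x_0',t}))_t$ consist of projections with sum
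$P=a_v(P)$. Hence they are equal.
\end{proof}

Let $P_{u,u'}$ be the sum of the $R^u_{x_0',t}$ over the conjugates $t$ of
$a_{u'}$ in $A(\mc G')$. For each $u$, these sum to $P$ over the vertices $u'$
of the same color. Suppose $u,v$ are adjacent and $P_{u,u'}P_{v,v'}\neq0$.
Then $R^u_{x_0',t}\,r^v_e\neq0$ for some conjugate $t$ of $a_{u'}$ and some
$e\ni x_0'$ with $t(e)$ a conjugate of $a_{v'}$. By Lemma~\ref{lem:field} for
$L=\la a_v\ra$, a non-trivial power of $t(e)$ commutes with $t$.

The vertices $u',v'$ are distinct, as their colors differ. If they were not
adjacent, $A(\mc G')$ would retract onto the free group on $a_{u'}$ and
$a_{v'}$. There, no conjugate of $a_{u'}$ commutes with a conjugate of a
non-trivial power of $a_{v'}$. So $u'$ and $v'$ are adjacent.
\end{proof}

\section{Coding an equivalence relation into graphs}\label{sec:graphs}

\begin{theorem}\label{thm:graphs}
Let $E$ be a $\Sigma^1_1$ equivalence relation on $\omega$. There are a
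finitely presented group $\Gamma_0$ and $\Gamma$-graphs $\mc G_n$ on a common
vertex set, with all the data of Lemma~\ref{lem:fp} computable uniformly in
$n$, such that:
\begin{enumerate}
\item if $n\mathrel{E}m$, there is an $X$-isomorphism from $\mc G_n$ to
$\mc G_m$;
\item if there is a quantum homomorphism $\mc G_n\to\mc G_m$, then
$n\mathrel{E}m$.
\end{enumerate}
\end{theorem}

We first give a linear system, then the group and the graphs, and then prove
the two statements as Lemmas~\ref{lem:yes} and~\ref{lem:no}.

\subsection*{The linear system}

Fix uniformly computable non-empty trees
$T_{n,m}\subseteq\omega^{<\omega}$ such that $n\mathrel{E}m$ if and only if
$T_{n,m}$ has an infinite path. A \emph{node} is an element of their disjoint
union. Let $V$ be the $\F$-vector space with basis $(w_n)_{n\in\omega}$. If
$\nu$ is the root of $T_{n,m}$, put $\partial\nu=w_n+w_m$.

We define \emph{types} by recursion. The only type over a root $\nu$ is $\nu$
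itself. If $\nu'$ is a child of $\nu$, a type over $\nu'$ is a pair
$t'=(\nu',f)$, where $f$ is a function from a finite subset of $\Z^2$ to the
types over $\nu$. We write $t'(z)$ for $f(z)$ and $\dom t'$ for $\dom f$.
One may think of a token of type $t'$ at the site $x$ as standing for tokens
of type $t'(z)$ at the sites $x-z$. Let $\Pi(t')\subseteq\Z^2$ consist of $0$
and the lattice paths which run from $0$, first horizontally and then
vertically, to the points of $\dom t'$. For a root $\nu$, let
$\Pi(\nu)=\{0\}$.

Let $\Theta_0$ be the space of finitely supported vectors over $\F$ whose
coordinates are indexed by the pairs $(t,z)$, where $t$ is a type and
$z\in\Pi(t)$. Put $\Theta=\Theta_0^3\oplus V$, and write its elements as
$\theta=(\theta^0,\theta^1,\theta^2,v)$. Let $s_0=0$, and let $s_1,s_2$ be the
standard basis of $\Z^2$. We use five subspaces of $\Theta$. Four of them are
\[D=\{\theta:\theta^0=\theta^1=\theta^2,\ v=0\},\qquad
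U_j=\{\theta:\theta^j=0,\ v=0\}\quad(j=0,1,2).\]
The fifth, $U$, is defined by the equations
\begin{align}
\theta^0_{t,z}&=\theta^j_{t,z+s_j}
&&\text{for $j=1,2$ and $z,z+s_j\in\Pi(t)$},\label{eq:wire}\\
\theta^0_{t,0}&=\sum_{(t',z)\,:\,t'(z)=t}\theta^0_{t',z}
&&\text{for each type $t$},\label{eq:child}\\
v&=\sum_{\nu\text{ a root}}\theta^0_{\nu,0}\,\partial\nu.\label{eq:root}
\end{align}
Each coordinate occurs in only finitely many equations, which we can list. So
all five subspaces are decidable. They are also infinite-dimensional; for $U$,
note that $\theta^1_{\nu,0}$ is unconstrained when $\nu$ is a root.

We write the action of $\Z^2$ on $X$ additively.

\begin{lemma}\label{lem:solve}
If $n\mathrel{E}m$, there are measurable maps $c,c'\colon X\to\Theta$ such
that almost everywhere
\[c(x)\in D,\qquad c'(x)+w_n+w_m\in U,\qquad
c'(x)+c(x-s_j)\in U_j\quad(j=0,1,2).\]
\end{lemma}

\begin{proof}
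Let $\nu_0,\nu_1,\dots$ be an infinite path through $T_{n,m}$. Let $X_0$ be an
invariant conull Borel set on which $\Z^2$ acts freely. For $r\geq1$, choose a
Borel set $X_r\subseteq X_{r-1}$ which is maximal subject to no two of its
points differing by a non-zero vector of sup-norm at most $2^r$. (A locally
finite Borel graph has a Borel maximal independent set \cite{KST}.) The
translates of $X_r$ by $[0,2^r)^2$ are disjoint, so $\mu(X_r)\leq4^{-r}$. By
maximality there is a Borel map $\delta_r\colon X_{r-1}\to\Z^2$ with
$\|\delta_r(x)\|_\infty\leq2^r$ and $x+\delta_r(x)\in X_r$.

For $x\in X_r$ we define a type $t_r(x)$ over $\nu_r$. Let $t_0(x)=\nu_0$. For
$r\geq1$, the domain of $t_r(x)$ is
$\{z: x-z\in X_{r-1},\ \delta_r(x-z)=z\}$, and its value at $z$ is
$t_{r-1}(x-z)$. If $t$ is a type over $\nu_r$ and $z\in\Pi(t)$, put
\[y_{t,z}(x)=1\quad\Longleftrightarrow\quad
x+z\in X_r\text{ and }t_r(x+z)=t.\]
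All coordinates over nodes off the path are $0$.

For $r\geq1$, the expected number of non-zero coordinates of $y(x)$ over
$\nu_r$ is
\[\int_{X_r}|\Pi(t_r(x))|\,d\mu
\leq\int_{X_r}\big(1+2^{r+1}|\dom t_r(x)|\big)\,d\mu
=\mu(X_r)+2^{r+1}\mu(X_{r-1}).\]
This is summable in $r$. So $y(x)$ has finite support, that is,
$y(x)\in\Theta_0$, for almost every $x$. Put
\[c(x)=(y(x),y(x),y(x),0),\qquad c'(x)=(y(x),y(x-s_1),y(x-s_2),0).\]
Only the condition on $U$ needs checking. Equation \eqref{eq:wire} holds
because $y_{t,z}(x)$ depends only on $t$ and $x+z$. Consider \eqref{eq:child}
for a type $t$ over $\nu_r$. A term on the right is $1$ exactly when
$x\in X_r$, $t_r(x)=t$, $z=\delta_{r+1}(x)$ and $t'=t_{r+1}(x+z)$. So there is
one such term if $y_{t,0}(x)=1$, and none otherwise. For the other types, both
sides of \eqref{eq:child} vanish. Finally, both sides of \eqref{eq:root} are
$\partial\nu_0=w_n+w_m$.
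\end{proof}

\subsection*{The group and the graphs}

We would like to use the five subspaces as vertex stabilizers, but they are
not finitely generated. The next lemma provides substitutes. It uses the
following consequence of \cite[Theorem 1.1]{BORS}: a finitely generated group
with solvable word problem embeds without distortion in a finitely presented
group with solvable word problem.

\begin{lemma}\label{lem:group}
There is a finitely presented group $\Gamma_0$ with solvable word problem,
together with a computable embedding $\Theta\leq\Gamma_0$ and finitely
generated subgroups $H$ and $B_S$, for $S\in\{D,U,U_0,U_1,U_2\}$, such that:
\begin{enumerate}
\item $\Theta\leq H$;
\item $B_S$ centralizes $\Theta$, and $B_S\cap H=S$;
\item membership in $H$ and in each $B_S$ is decidable.
\end{enumerate}
\end{lemma}

\begin{proof}
Index a basis of $\Theta$ computably by $\Z$, and let $H=\Theta\rtimes\Z$ be
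the lamplighter group. Let $B$ be the following group of matrices, of the kind
introduced by P.\ Hall \cite{Hall}:
\[\begin{pmatrix}1&a&c\\0&\xi^j&b\\0&0&1\end{pmatrix},\qquad
a,b,c\in\F[\xi,\xi^{-1}],\quad j\in\Z.\]
It is $3$-generated. The matrices with $a=b=0$ and $j=0$ form a central
subgroup, which is an infinite-dimensional $\F$-vector space.

For each $S$, take a copy $B_S$ of $B$ and identify this central subgroup
computably with $S$. Let $C_S$ be the quotient of $B_S\times\Theta$ which
identifies the two copies of $S$. Then $B_S$ and $\Theta$ embed in $C_S$ as
commuting decidable subgroups with intersection $S$. Let $\Delta$ be the
amalgam of $H$ and the five groups $C_S$ over $\Theta$. It is generated by $H$
and the $B_S$. We have $C_S\cap H=\Theta$, so $B_S\cap H=S$. By the normal
form theorem, $\Delta$ has solvable word problem, and membership in $H$ and in
$B_S$ is decidable.

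Embed $\Delta$ without distortion in a finitely presented group $\Gamma_0$
with solvable word problem. Since there is no distortion, a finite search
decides whether a word of $\Gamma_0$ lies in $\Delta$, and if so rewrites it
in the generators of $\Delta$.
\end{proof}

We now define $\mc G_n$, naming each color by its representative vertex. Fix a
finite generating set of $\Gamma=\Gamma_0\times\Z^2$, and let $\gamma$ range
over it. The vertices $o,o_\gamma,o'_\gamma,b,b'$ have trivial stabilizer. For
every $g\in\Gamma$ there is a path
\[go,\quad go_\gamma,\quad go'_\gamma,\quad g\gamma o.\]
There are six more colors. Their stabilizers, and the remaining edges, are as
follows, for all $g\in\Gamma$.
\[\begin{array}{c|c|l}
\text{color}&\text{stabilizer}&\text{edges}\\\hline
h&H&gh\text{ is adjacent to }go,\ gb,\ gb'\\
d&B_D&gd\text{ is adjacent to }go,\ gb\\
u&B_U&gu\text{ is adjacent to }gb',\ gw_no\\
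u_j\ (j=0,1,2)&B_{U_j}&gu_j\text{ is adjacent to }gb',\ gs_jb
\end{array}\]
Only the edges between the colors $u$ and $o$ depend on $n$.

A vertex with trivial stabilizer has exactly one neighbor of each color to
which its color is joined. Every edge has an endpoint with trivial stabilizer.
So by Lemma~\ref{lem:group}, equality and adjacency are decidable uniformly in
$n$.

\begin{lemma}\label{lem:yes}
If $n\mathrel{E}m$, there is an $X$-isomorphism from $\mc G_n$ to $\mc G_m$.
\end{lemma}

\begin{proof}
Take $c,c'$ from Lemma~\ref{lem:solve}. Use $c$ for the color $b$, use $c'$
for the colors $b',u,u_0,u_1,u_2$, and use the constant $1$ for the others.
The map $\sigma^x$ is well defined because each $B_S$ centralizes $\Theta$ and
acts trivially on $X$. It is an involution because $\Theta$ has exponent $2$
and acts trivially on $X$. The conditions in Lemma~\ref{lem:solve} are
symmetric in $n$ and $m$. So it suffices to show that $\sigma^x$ sends edges
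of $\mc G_n$ to edges of $\mc G_m$.

The edges at $gh$ and $gd$ are preserved because $\Theta\leq H$ and
$D\leq B_D$. The paths through $go_\gamma$ are fixed. The two ends of an edge
from $gb'$ to $gu$ or $gu_j$ are moved by the same element. Two kinds of edges
remain. Write $x_g=g^{-1}x$.
\begin{itemize}
\item The edge $\{gu,gw_no\}$ goes to $\{gc'(x_g)u,\ gw_no\}$. In $\mc G_m$,
the $u$-neighbor of $gw_no$ is $gw_nw_m^{-1}u$. This equals $gc'(x_g)u$, since
$c'(x_g)+w_n+w_m\in U$.
\item The edge $\{gu_j,gs_jb\}$ goes to
$\{gc'(x_g)u_j,\ gs_jc(x_g-s_j)b\}$. As $s_j$ is central, the $u_j$-neighbor
of the second vertex is $gc(x_g-s_j)u_j$. This equals the first vertex, since
$c'(x_g)+c(x_g-s_j)\in U_j$.\qedhere
\end{itemize}
\end{proof}

For the converse, an ordinary homomorphism would give a solution of the linear
system on $\Z^2$. By \eqref{eq:wire} and \eqref{eq:child}, a non-zero
coordinate over a node forces one over a child, and so we would get an
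infinite path. The proof below runs this argument with operators.

\begin{lemma}\label{lem:no}
If there is a quantum homomorphism $\mc G_n\to\mc G_m$, then $n\mathrel{E}m$.
\end{lemma}

\begin{proof}
Let $M_v$ be the measurement at the vertex $v$. A measurement can be pushed
forward along a function, by summing projections over the fibers. Suppose that
$v$ has trivial stabilizer and $\tilde v$ is adjacent to $v$. Let $\phi$ send
each vertex of $\mc G_m$ with the color of $v$ to its unique neighbor with the
color of $\tilde v$. Then $P_{v,v'}\leq P_{\tilde v,\phi(v')}$ for every $v'$.
Both families sum to $1$, so
\begin{equation}\label{eq:push}
M_{\tilde v}\text{ is the pushforward of }M_v\text{ along }\phi.
\end{equation}

When $v$ has trivial stabilizer we regard $M_v$ as taking values in $\Gamma$.
For $\Gamma$-valued measurements, let $Ng$ be the pushforward of $N$ along
right multiplication by $g$. For $J\leq\Gamma$, write $N\equiv N'\pmod J$ if
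the pushforwards to $\Gamma/J$ agree. Congruence modulo $J_1$ and modulo $J_2$
implies congruence modulo $J_1\cap J_2$, because the projection for
$g(J_1\cap J_2)$ is the product of the projections for $gJ_1$ and $gJ_2$.

Put $M=M_o$ and $w=w_n+w_m$. For $q\in\Z^2$, put $N_q=M_{qb}q^{-1}$ and
$N'_q=M_{qb'}q^{-1}$.

\begin{claim}
For all $q\in\Z^2$ and $j=0,1,2$,
\[N_q\equiv M\pmod D,\qquad N'_q\equiv Mw\pmod U,\qquad
N'_q\equiv N_{q+s_j}\pmod{U_j}.\]
\end{claim}
\begin{proof}
Applying \eqref{eq:push} along the paths through the vertices $go_\gamma$
gives $M_{go}=Mg$ for all $g\in\Gamma$. Recall that $\Z^2$ is central in
$\Gamma$. Applying \eqref{eq:push} with $\tilde v=qd$, $qu$ and $qu_j$ gives
the three congruences modulo $B_D$, $B_U$ and $B_{U_j}$. Applying it with
$\tilde v=qh$ shows that all the measurements in the claim are congruent
modulo $H$. Now use $B_S\cap H=S$.
\end{proof}

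By choosing coset representatives, fix $\kappa\colon\Gamma\to\Theta$ with
$\kappa(g\theta)=\kappa(g)+\theta$ for $\theta\in\Theta$. For a linear
functional $\lambda\colon\Theta\to\F$ and a $\Gamma$-valued measurement
$N=(N(g))_g$, define a unitary
\[\lambda[N]=\sum_{g\in\Gamma}(-1)^{\lambda(\kappa(g))}N(g).\]
The map $\lambda\mapsto\lambda[N]$ is a homomorphism, and takes pointwise
convergence to strong convergence. Therefore
\[Q=\{\lambda:\lambda[N_q]=\lambda[M]\text{ for all }q\},\qquad
Q'=\{\lambda:\lambda[N'_q]=\lambda[M]\text{ for all }q\}\]
are subspaces which are closed under pointwise limits. Write $S^\perp$ for the
functionals vanishing on $S$. If $\lambda\in S^\perp$, then $\lambda[N]$
depends only on $N$ modulo $S$. So the claim gives:
\begin{enumerate}
\item[(a)] $D^\perp\subseteq Q$;
\item[(b)] $Q\cap U_j^\perp=Q'\cap U_j^\perp$ for $j=0,1,2$;
\item[(c)] if $\lambda\in U^\perp$, then $\lambda\in Q'$ if and only if
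$\lambda(w)=0$.
\end{enumerate}

\begin{claim}
If $t$ is a type over a node of a tree with no infinite path, then the
coordinate functional $\theta^0_{t,0}$ lies in $Q'$.
\end{claim}
\begin{proof}
Call a pair $(t,z)$ \emph{quiet} if $\theta^0_{t,z}\in Q'$. We have
$\theta^j_{t,z}\in U_j^\perp$ and $\theta^0_{t,z}+\theta^j_{t,z}\in D^\perp$.
So by (a) and (b), for each $j$, the pair $(t,z)$ is quiet if and only if
$\theta^j_{t,z}\in Q'$.

By (c), the sum of the two sides of any instance of \eqref{eq:wire} or
\eqref{eq:child} is a functional in $Q'$. The set $\Pi(t)$ is connected, so
\eqref{eq:wire} shows that whether $(t,z)$ is quiet depends only on $t$. As
$Q'$ is closed under pointwise limits, \eqref{eq:child} shows that the types
over a node are quiet if the types over all its children are quiet. The claim
follows by well-founded induction.
\end{proof}

Define $\chi\colon V\to\F$ by letting $\chi(w_l)=1$ exactly when
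$l\mathrel{E}n$. Consider the functional
\[\lambda(\theta)=\chi(v)+\sum_{\nu\text{ a root}}\chi(\partial\nu)\,\theta^0_{\nu,0}.\]
Its first summand lies in $D^\perp\cap U_0^\perp$, and hence in $Q'$. If
$\chi(\partial\nu)=1$, then $\nu$ is the root of the tree for an inequivalent
pair, so $\theta^0_{\nu,0}\in Q'$ by the last claim. Thus $\lambda\in Q'$. By
\eqref{eq:root}, $\lambda\in U^\perp$. Now (c) gives $\chi(w_n+w_m)=0$, which
says that $m\mathrel{E}n$.
\end{proof}

This completes the proof of Theorem~\ref{thm:graphs}.

\section{The completeness theorems}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
Let $G_n=G(\mc G_n)$ for the graphs of Theorem~\ref{thm:graphs}. By
Lemma~\ref{lem:fp} these groups are icc, and have uniformly computable finite
presentations and uniformly solvable word problem. If $n\mathrel{E}m$, then
Theorem~\ref{thm:positive} applies. If $G_n$ and $G_m$ are von Neumann
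equivalent, then Theorem~\ref{thm:rigid} gives a quantum homomorphism
$\mc G_n\to\mc G_m$, and so $n\mathrel{E}m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem~\ref{thm:strong}, every $\Sigma^1_1$ equivalence relation
computably reduces to each of the three relations. It remains to see that they
are $\Sigma^1_1$. The multiplication tables of finitely presented groups $G$
and $H$ are uniformly arithmetical in the presentations.

Let $G\times H$ act on the pairs $(a,b)\in G^H\times H^G$ by
\[(g,h)(a,b)=\big(g\,a(h^{-1}\,\cdot\,),\ h\,b(g^{-1}\,\cdot\,)\big).\]
The sets $F_G=\{a(1)=1\}$ and $F_H=\{b(1)=1\}$ are fundamental domains for $G$
and $H$. A measure coupling with fundamental domains $\Omega_G,\Omega_H$ maps
equivariantly to this space: send $\omega$ to the pair determined by
$h^{-1}\omega\in a(h)\Omega_G$ and $g^{-1}\omega\in b(g)\Omega_H$. Hence $G$
and $H$ are measure equivalent if and only if some invariant Borel measure on
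$G^H\times H^G$ gives $F_G$ and $F_H$ finite positive mass. They are orbit
equivalent if and only if there is such a measure for which
$F_G\triangle F_H$ is null. The measure is coded by its values on the cylinder
sets contained in $F_G$. By Kolmogorov's extension theorem, all the required
conditions are arithmetical in this code.

Finally, $G$ and $H$ are W$^*$-equivalent if and only if there is an
orthonormal basis $(\xi_g)_{g\in G}$ of $\ell^2(H)$ with $\xi_1=\delta_1$,
$\xi_g*\xi_{g'}=\xi_{gg'}$, and $\xi_{g^{-1}}(h)=\overline{\xi_g(h^{-1})}$.
Indeed, convolution by these vectors gives a copy of $G$ in the unitary group
of $L(H)$ which generates $L(H)$ and has the regular trace. These conditions
are arithmetical in $(\xi_g)$.
\end{proof}

\begin{corollary}\label{cor:one}
There is a finitely presented group $G$ with solvable word problem such that
the finite presentations of groups measure equivalent to $G$ form a
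$\Sigma^1_1$-complete set. The same $G$ works for orbit equivalence and for
W$^*$-equivalence.
\end{corollary}

\begin{proof}
Let $A$ be a $\Sigma^1_1$-complete set containing $0$. Apply
Theorem~\ref{thm:strong} to the equivalence relation whose only non-singleton
class is $A$, and take $G=G_0$.
\end{proof}

Our groups contain infinite abelian groups of exponent $2$, and the coding
depends on having abelian subgroups of infinite rank. So the proof says
nothing about the classes of groups defined by curvature conditions.

\begin{question}
Is measure equivalence, or W$^*$-equivalence, $\Sigma^1_1$-complete for
hyperbolic groups? For CAT(0) groups?
\end{question}

\end{document}
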